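\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
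\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}

\begin{document}

\title[K-stability of singular complete intersections]{K-stability of singular Fano complete intersections of higher index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J45, 32Q20 (primary), 13A18, 14M10 (secondary).}

\begin{abstract}
We study Fano complete intersections with isolated singularities whose degrees are large compared with the codimension. The dimension and the Fano index may be arbitrarily large. We show that the K-polystable limit of a smoothing of such a variety is either the variety itself or is centered at one of its singular points. We deduce that, if the singularities are ordinary, then the variety is K-stable if and only if it is not a cone. The proof extends the limit to a degeneration of the ambient affine space and studies the action of the translations on it.
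\end{abstract}

\maketitle

\section{Introduction}

A basic problem in K-stability is to decide which Fano complete intersections carry K\"ahler--Einstein metrics. The smooth ones are expected to be K-stable, apart from linear spaces and quadrics; see \cite[Problem 6]{XZ26} and \cite[Conjectures 1.1 and 1.2]{CDG26}. The main results in this direction come from \cite{AGP06,Fuj19,Zhu20,AZ22,AZ23,LiuXu26,Hu26,CDG26}.

\begin{thm}[\emph{loc. cit.}]\label{thm:known}
Let $X\subseteq\bP^{n+k}$ be a smooth Fano complete intersection of dimension $n\ge2$, codimension $k$ and index $r$ which is neither a linear space nor a quadric. Then $X$ is K-stable in the following cases.
\begin{enumerate}
\item $X$ is a hypersurface of degree $d$, and $d\le4$, or $n\le 2d$, or $n\ge r^3$.
\item $X$ is an intersection of two quadrics.
\item $r=1$, and either $n\ge10k$ or $X$ has multidegree $(2,n)$.
\item $X$ is general among the complete intersections of its multidegree.
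\end{enumerate}
\end{thm}

Much less is known about singular complete intersections, although these are the ones needed to describe the boundary of the K-moduli space. Intersections of two quadrics and cubic hypersurfaces have been treated by the moduli continuity method \cite{OSS16,SS17,LX19}; see \cite[\S1.3]{LiuXu26} for the recent work of Kong--Shen--Zhao--Zhao and Pan--Wu on cubics. These arguments depend on the anticanonical volume being large. At the other extreme, Liu and Zhuang \cite{LZ} proved K-stability for many singular complete intersections of index one, such as hypersurfaces of large dimension $n$ with ordinary points of multiplicity at most $n-5$. Their proof passes through birational superrigidity, which fails as soon as the index is at least two.

In this paper we treat singular complete intersections with no upper bound on the index, and we find the exact restriction on their ordinary singularities. Throughout, $X\subseteq\bP^{n+k}$ is a complete intersection of dimension $n$ and degrees $d_1,\dots,d_k$, with index $r=n+k+1-\sum d_i>0$. We put $d=\min d_i$ and assume
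\begin{equation}\label{eq:star}\tag{$*$}
d\ge 20000\,k,\qquad\text{and}\qquad rd\ge5k(n+1)\ \text{ if }k\ge2 .
\end{equation}
The second inequality only excludes small indices. For instance, when the degrees are equal it holds for all $r\ge6k^2$.

\begin{defn}\label{defn:ordinary}
A point $p\in X$ is \emph{semi-quasihomogeneous} if there are linear coordinates with $p=[1:0:\dots:0]$, positive integer weights for $x_1,\dots,x_{n+k}$, and generators $f_1,\dots,f_k$ of the ideal of $X$ of degrees $d_1,\dots,d_k$, with the following properties. Let $g_i$ be the part of $f_i(1,x_1,\dots,x_{n+k})$ of lowest weighted degree.
\begin{enumerate}
\item The differentials of the $g_i$ are independent at each of their nonzero common zeros.
\item The same is true for the subfamily of those $g_i$ whose weighted degree is not maximal.
\end{enumerate}
The point is \emph{ordinary} if all the weights can be taken to be $1$. It is \emph{of low degree} if one can arrange that each $g_i$ has usual degree at most $d_i/2$.
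\end{defn}

For a hypersurface, ordinary means that the projective tangent cone is smooth, as in \cite{LZ}. For $k\ge2$ the definition is more restrictive than that. It includes all nodes, and the singular point of a general complete intersection whose equations have prescribed multiplicities at $p$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:star}. Suppose that every singular point of $X$ is ordinary, or semi-quasihomogeneous of low degree. Then $X$ is K-stable if and only if it is not a cone.
\end{thm}

No bound is imposed on the number of singular points, or on the multiplicities of the ordinary ones. By \cite{LXZ22}, the K-stable varieties in the theorem admit K\"ahler--Einstein metrics. We record two special cases.

\begin{cor}\label{cor:main}\leavevmode
\begin{enumerate}
\item A nodal Fano complete intersection of $k$ hypersurfaces of degree $d\ge20000\,k$ is K-stable if its index is at least $6k^2$.
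\item A Fano hypersurface of degree $d\ge20000$ and of any index is K-stable if its singularities are ordinary of multiplicity less than $d$.
\end{enumerate}
\end{cor}

In index one and large dimension, (2) replaces the bound $n-5$ of \cite[Theorem 1.2]{LZ} by $n$, which is optimal for K-stability. For GIT stability of singular hypersurfaces, criteria of this kind are due to Mordant \cite{Mor24} and Park \cite{Par25}.

Theorem \ref{thm:main} comes from a localization statement which holds for arbitrary isolated singularities. Take a one-parameter smoothing of $X$ with K-stable general fibre. After a base change it can be filled in by a K-polystable variety $X_0$. This variety is a divisor over the total space of the original family, so it has a center in $X$ (see \S\ref{sec:models}).

\begin{thm}\label{thm:center}
Assume \eqref{eq:star}, and suppose that $X$ has isolated singularities. Then either $X_0\cong X$, or the center of $X_0$ is a singular point of $X$.
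\end{thm}

We do not settle the conjecture for all smooth complete intersections, since \eqref{eq:star} excludes degrees that are small compared with $k$. The constant $20000$ has not been optimized.

The idea of the proof is as follows. The affine space $\bA^{n+k+1}$ is the total space of a deformation of the cone over a complete intersection. We let it degenerate along with the complete intersection, to a cone $Y$ which is a \emph{nontrivial} deformation of the cone over $X_0$. The adjunction theorem for local volumes of \cite{LZ} shows that $Y$, with a natural boundary, is K-semistable. The translations of affine space specialize to vector fields of degree $-1$ on $Y$. If the center is not a singular point, these vector fields move the $k$ deformation parameters. We show that they have no other directions to move in, and then that they trivialize the deformation. This is a contradiction unless $X_0$ is the given complete intersection.

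Several ingredients have a history. The use of a K-polystable replacement belongs to the moduli continuity method, and the semistability of its tangent sheaf is used in \cite{LiuXu26}. The choice of $Y$ is modelled on Langton's argument \cite{Lan75}. The Koszul complex in Lemma \ref{lem:koszul} is the one used to prove stability of tangent bundles of complete intersections \cite{PW95}. Estimating orders of vanishing by differentiating sections is in the spirit of \cite{EKL95}.

The necessary background is in \S\ref{sec:prelim}. We construct $Y$ in \S\ref{sec:thick}, and prove the estimates on valuations and vector fields in \S\ref{sec:fields}. In \S\ref{sec:criterion} we give a criterion for a K-polystable limit to be a complete intersection, which contains Theorem \ref{thm:center}. Theorem \ref{thm:main} is proved in \S\ref{sec:main}.

\section{Preliminary}\label{sec:prelim}

\subsection{Notation and conventions}

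Varieties are defined over $\bC$ unless another field is named. We follow \cite{KM98} for singularities of pairs and \cite{Xu25} for K-stability. We set
\[
N=n+k+1,\qquad u=\frac r{n+1},
\]
so that $0<u<1$, and we write $x=(x_0,\dots,x_{N-1})$. Let $\bK=\bigcup_p\bC((t^{1/p}))$, with valuation $\val$, valuation ring $\bO$ and maximal ideal $\fm$. A \emph{lattice} in a finite-dimensional $\bK$-vector space is the $\bO$-span of a basis.

A \emph{$c$-vector field} on a normal affine variety $\Spec B$ is a section of $\bigwedge^cT$ over the smooth locus. Equivalently, it is an alternating map $B^c\to B$ which is a derivation in each variable. If $B$ is graded, the field has degree $\delta$ if it raises the total degree by $\delta$.

On a klt variety, the log canonical threshold of an ideal is at most the codimension of any component of its zero locus. To see this, localize at a component of codimension $p$ and take a reduction of the ideal with $p$ generators.

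\subsection{Local volumes}

The local volume $\hvol(o,Y,\Delta)$ of an $N$-dimensional klt singularity is the infimum of $A_{Y,\Delta}(w)^N\vol(w)$ over the valuations $w$ centered at $o$.

\begin{thm}[{\cite[Theorem 4.6]{LZ}}]\label{thm:adj}
Let $o\in(Y,\Delta)$ be a klt singularity of dimension $N$. Let $H\ni o$ be a normal reduced Cartier divisor, with coefficient $\gamma$ in $\Delta$. Then
\[
\frac{\hvol(o,Y,\Delta)}{N^N}\ge(1-\gamma)\frac{\hvol(o,H,(\Delta-\gamma H)|_H)}{(N-1)^{N-1}}.
\]
\end{thm}

\subsection{K-polystable models}\label{sec:models}

Let $F_1,\dots,F_k\in\bO[x]$ be forms of degrees $d_1,\dots,d_k$ which define a smooth complete intersection over $\bK$.

\begin{defn}
A \emph{K-polystable model} is a finitely presented graded $\bO$-subalgebra $\cR\subseteq\bK[x]/(F)$ whose graded pieces are lattices, such that
\[
\bar R:=\cR/\fm\cR\cong\bigoplus_{m\ge0}H^0(X_0,mL).
\]
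Here $X_0$ is a K-polystable klt Fano variety and $L$ is a Weil divisor with $rL\sim-K_{X_0}$.
\end{defn}

Such a model exists if $F$ comes from a family over a smooth pointed curve with K-stable general fibre. Indeed, by properness of K-moduli \cite{LXZ22,Xu25}, after a finite base change the punctured family extends to a $\bQ$-Gorenstein family $\cX$ with K-polystable central fibre $X_0$. Let $\cL$ be the closure of a hyperplane section. As $X_0$ is irreducible, $r\cL\sim-K_{\cX}$ over a neighbourhood of the marked point. The sheaves $\cO(m\cL)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM98}, so they restrict to divisorial sheaves $\cO(mL)$ on $X_0$. By Kawamata--Viehweg vanishing, the section ring of $\cL$ gives a K-polystable model.

Since $\bar R$ is a domain, $v(g)=\max\{\lambda\mid t^{-\lambda}g\in\cR\}$ is a valuation. We may replace each $\cR_m$ by $t^{\lambda m}\cR_m$, and we always use this to arrange that $\min_av(x_a)=0$. There is then a graded homomorphism $\bC[x]\to\bar R$. Its kernel defines a nonempty subvariety of the special fibre $(\bar F=0)\subseteq\bP^{N-1}$, called the \emph{center} of the model.

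\begin{lem}\label{lem:cone}
The cone $\Spec\bar R$ is klt and Gorenstein, and its canonical module is generated in degree $r$. Moreover:
\begin{enumerate}
\item its local volume at the vertex is $r^{n+1}\prod d_i$;
\item a nonzero homogeneous $c$-vector field on it has degree at least $-uc$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is standard. The grading of $\bar R$ defines a Koll\'ar component $X_0$, with zero different and log discrepancy $r$. A K-semistable Koll\'ar component computes the local volume \cite[Theorem A]{LX20}, and $(L^n)=\prod d_i$. This gives (1).

Over the smooth locus of $X_0$, the invariant vector fields on the punctured cone form an extension $\cV$ of $T_{X_0}$ by $\cO_{X_0}$, with class a nonzero multiple of $c_1(X_0)$. The variety $X_0$ is K\"ahler--Einstein by \cite{LXZ22}. Hence this \emph{canonical extension} is slope polystable with respect to $-K_{X_0}$ \cite[Theorem B]{DGP24}. So the reflexive exterior power $\bigwedge^c\cV$ is $L$-semistable of slope $uc\,(L^n)$. A nonzero $c$-vector field of degree $\delta$ gives a nonzero map $\cO(-\delta L)\to\bigwedge^c\cV$, and therefore $-\delta\le uc$.
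\end{proof}

\subsection{Gauss extensions}\label{sec:gauss}

We call a valuation of a function field \emph{divisorial} if it has the form $w=\lambda\ord_E$ with $\lambda\in\bQ_{\ge0}$. This includes the trivial valuation. For a nonzero rational form $\Omega$ of top degree, put $A_\Omega(w)=\lambda(1+\ord_E\Omega)$. This number does not change if we extend $w$ to a finite field extension and pull back $\Omega$; see the proof of \cite[Proposition 5.20]{KM98}.

Let $w_0$ be a divisorial valuation of a function field $\mathbb F$, and let $\beta\in\bQ$. The \emph{Gauss extension} of $w_0$ to $\mathbb F(y)$ in which $y$ has weight $\beta$ is given by $w(\sum c_iy^i)=\min_i(w_0(c_i)+i\beta)$. It is divisorial, and
\begin{equation}\label{eq:gauss}
A_{\Omega_0\wedge dy}(w)=A_{\Omega_0}(w_0)+\beta
\end{equation}
for any nonzero top form $\Omega_0$ of $\mathbb F$.

Conversely, after a finite extension of $\mathbb F$, every divisorial valuation of $\mathbb F(y)$ is a Gauss extension with respect to $y-y_0$ for some $y_0\in\mathbb F$. This is clear if the valuation is trivial on $\mathbb F$. Otherwise the extension of residue fields is transcendental, and the statement is the standard description of such extensions \cite{APZ88}.

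\section{Degenerations of the ambient space}\label{sec:thick}

Fix a K-polystable model $\cR$.

\begin{defn}
A \emph{thickening of level $b\in\bQ$} is a graded $\bO$-subalgebra $\cS\subseteq\bK[x]$ whose graded pieces are lattices, which contains the elements $y_i=t^{-b}F_i$, and for which restriction induces an isomorphism $\cS/(y_1,\dots,y_k)\cong\cR$. We put
\[
B=\cS/\fm\cS,\qquad Y=\Spec B,\qquad\Delta=\sum_{i=1}^k\Big(1-\frac u{d_i}\Big)(y_i=0),
\]
and let $o\in Y$ be the vertex. The thickening \emph{splits} if $B$ has commuting derivations $\eta_1,\dots,\eta_k$ of degrees $-d_1,\dots,-d_k$ with $\eta_i(y_l)=\delta_{il}$.
\end{defn}

\begin{lem}\label{lem:thick}
Let $\cS$ be a thickening of level $b$.
\begin{enumerate}
\item The $y_i$ form a regular sequence in $B$, and $B$ is a finitely generated normal Gorenstein domain. Its canonical module has a generator $\Omega$ of degree $N$. The pair $(Y,\Delta)$ is klt.
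\item We have $\bO[x]\subseteq\cS$ and $b\ge0$.
\item We have $\hvol(o,Y,\Delta)\ge(uN)^N$.
\item For $c\ge1$, there is no nonzero $c$-vector field of degree $-c$ on $Y$ whose contraction with every $dy_i$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
The Hilbert series of $B$ is $(1-q)^{-N}$, and that of $B/(y)=\bar R$ is $(1-q)^{-N}\prod(1-q^{d_i})$. So the $y_i$ form a regular sequence. The rest of (1) follows from Lemma \ref{lem:cone} and inversion of adjunction, by lifting through one $y_i$ at a time. All the intermediate quotients are normal.

Since $d_i\ge2$, we have $\cS_1=\cR_1$, and so $\bO[x]\subseteq\cS$. Thus $t^by_i\in\cS$, while $y_i\notin\fm\cS$. This proves (2).

Applying Theorem \ref{thm:adj} to the $k$ divisors in turn, we get
\[
\frac{\hvol(o,Y,\Delta)}{N^N}\ge\prod_{i=1}^k\frac u{d_i}\cdot\frac{r^{n+1}\prod d_i}{(n+1)^{n+1}}=u^N,
\]
which is (3).

Let $\theta\colon B^c\to B$ be a field as in (4). It is multilinear over $\bC[y]$. Take the largest $p$ for which its image lies in $(y)^p$. Then $\theta$ induces a nonzero map
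\[
\bar R^{\,c}\to(y)^p/(y)^{p+1}=\bigoplus_{|\alpha|=p}\bar R\,y^\alpha .
\]
One of its components is a nonzero homogeneous $c$-vector field on $\Spec\bar R$ of degree at most $-c$. As $u<1$, this contradicts Lemma \ref{lem:cone}(2).
\end{proof}

\begin{prop}\label{prop:nonsplit}
There is a thickening which does not split.
\end{prop}

\begin{proof}
Choose finitely many homogeneous generators $g=(g_1,\dots,g_p)$ of $\cR$, and finitely many homogeneous polynomials $P_\beta$ over $\bO$ which generate the relations among them. Choose monomials $Q_\gamma$ such that the $Q_\gamma(g)$ form an $\bO$-basis of $\cR$. For any homogeneous lifts $\tilde g$ of $g$ to $\bK[x]$, the products $Q_\gamma(\tilde g)F^\alpha$ form a $\bK$-basis of $\bK[x]$. Write
\[
P_\beta(\tilde g)=\sum_{\gamma,\ \alpha\ne0}c_{\beta\gamma\alpha}\,Q_\gamma(\tilde g)F^\alpha,
\qquad
b(\tilde g)=\max\frac{-\val(c_{\beta\gamma\alpha})}{|\alpha|}.
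\]

Suppose that $b\ge b(\tilde g)$, and put $y_i=t^{-b}F_i$. Then each $P_\beta(\tilde g)$ lies in the ideal $(y)$ of $\bO[\tilde g,y]$. By induction on the degree, the products $Q_\gamma(\tilde g)y^\alpha$ form an $\bO$-basis of $\bO[\tilde g,y]$. Hence this algebra is a thickening of level $b$. In particular thickenings exist, and $b(\tilde g)\ge0$ by Lemma \ref{lem:thick}(2).

Fix one such thickening $\cS'$, of level $b'$. We claim that $b(\tilde g)$ attains a minimum on the set of lifts lying in $\cS'$. These lifts are parametrized by the $\bO$-points of an affine space. The $c_{\beta\gamma\alpha}$ are polynomial functions on this space, because changing the lifts changes the basis $Q_\gamma(\tilde g)F^\alpha$ by a matrix which is unipotent for the $(F)$-adic filtration.

After taking powers and clearing denominators, the claim becomes the following statement. Let $I$ be an ideal containing a power of $t$ in a polynomial ring over some $\bC[[t^{1/e}]]$. Then the valuation of $I$ attains a maximum on the $\bO$-points. To see this, pass to the normalized blowup of $I$. The valuation of $I$ is bounded by the largest of the ratios $\ord_E(I)/\ord_E(t)$, where $E$ runs over the components of the special fibre. An $\bO$-point through a general point of the corresponding component attains the bound.

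Let $\tilde g$ attain the minimum $b$. Then $b\le b'$, so $\cS=\bO[\tilde g,t^{-b}F]$ is contained in $\cS'$. Suppose that $\cS$ splits. The $\eta_i$ are locally nilpotent for degree reasons. Hence $B=B'[y_1,\dots,y_k]$, where their common kernel $B'$ maps isomorphically onto $\bar R$. We can modify $\tilde g$ by elements of $(y)\cS$ to get lifts $\tilde g'$ in $\cS$ whose reductions lie in $B'$. Then $P_\beta(\tilde g')\in\fm\cS$ for every $\beta$. The products $Q_\gamma(\tilde g')y^\alpha$ are again an $\bO$-basis of $\cS$, so $b(\tilde g')<b$. This is a contradiction.
\end{proof}

\section{Valuations and vector fields}\label{sec:fields}

Fix a thickening. In this section a \emph{valuation} is a $\bG_m$-invariant divisorial valuation $w$ of $\bC(Y)$. It need not have a center on $Y$. We write $A(w)=A_\Omega(w)$, which is the log discrepancy $A_Y(w)$ when $w\ge0$ on $B$. On homogeneous elements of $B$, the function $|w|$ is bounded by a constant times the degree.

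\subsection{Averages}

It is convenient to use the language of probability. For $s>0$ put $q=\exp(-s)$. Give each element of degree $m$ in a homogeneous basis of $B$ the probability $(1-q)^Nq^m$. If the basis is compatible with the filtration defined by $w$, we get a random variable $W=sw$, whose law does not depend on the basis. Any two filtrations admit a common compatible basis, and we use such a basis whenever two variables occur together.

We write $\Pr_s$ and $\bE_s$ for probability and expectation. We write $\Pr$ and $\bE$ for their limits along a fixed ultrafilter with $s\to0$. Our variables are bounded by a constant times $s\deg$, whose moments stay bounded. Counting basis elements gives
\[
\bE\exp(-\lambda W)=\vol(\deg+\lambda w)
\]
for small rational $\lambda>0$.

If $w\ge0$ on $B$, and $w\ge1$ on a regular sequence of $m$ elements of degree one, then comparison with the adic filtration of that sequence gives
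\begin{equation}\label{eq:regular}
\bE\exp(-\lambda W)\le(1+\lambda)^{-m}\quad(\lambda>0),\qquad\bE W\ge m .
\end{equation}

\begin{lem}\label{lem:ks}
Every valuation $w$ satisfies
\[
A(w)-\sum_{i=1}^k\Big(1-\frac u{d_i}\Big)w(y_i)\ge u\,\bE W.
\]
In particular, $A(w)\ge u\,\bE W$ if $w(y_i)\ge0$ for all $i$.
\end{lem}

\begin{proof}
Denote the left side by $A'$. For small rational $\lambda>0$, the valuation $\deg+\lambda w$ is centered at $o$. Since $N-\sum(d_i-u)=uN$, its log discrepancy for $(Y,\Delta)$ is $uN+\lambda A'$. By Lemma \ref{lem:thick}(3),
\[
(uN+\lambda A')^N\big(1-\lambda\,\bE W+O(\lambda^2)\big)\ge(uN)^N.
\]
Compare the terms of first order in $\lambda$.
\end{proof}

\subsection{Degrees along orbits}\label{sec:orbits}

Let $\partial_1,\dots,\partial_j$ be commuting derivations of $B$ of degree $-1$, linearly independent over $\bC(Y)$. They are locally nilpotent, and define a generically free action of $\bG_a^j$. If $\mathbb F$ is the field of invariants, we can therefore write
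\[
\bC(Y)=\mathbb F(z_1,\dots,z_j),\qquad B\subseteq\mathbb F[z_1,\dots,z_j],\qquad\partial_a=\partial/\partial z_a .
\]
The units of $B$ are constant, so $\Omega$ is invariant. Thus $\Omega=\Omega_0\wedge dz_1\wedge\dots\wedge dz_j$ for a top form $\Omega_0$ of $\mathbb F$. Let $\zeta$ be the total degree in $z$. Then $-\zeta$ is a valuation, and \eqref{eq:gauss} gives
\begin{equation}\label{eq:Azeta}
A(-\zeta)=-j.
\end{equation}
Let $T$ be the random variable $s\zeta$.

\begin{lem}\label{lem:count}
We have $\bE T\le j$ and $\bE(T-j)_+\le\sqrt j$. Suppose moreover that $w$ is a valuation and $\nu>0$, with $w(\partial_ag)\ge w(g)+\nu$ for all $a$ and all $g\in B$.
\begin{enumerate}
\item If $w\ge0$ on $B$, then $\nu\,\bE T\le j\,\bE W$. If in addition $j=1$, then $\bE T<1$.
\item For all $\mu\in\bR$ and $D>0$,
\[
\nu\,\bE\big[T\cdot\mathbf 1_{|W-\mu|\le D}\big]\le2D\,\bE(j-T)_+ .
\]
\end{enumerate}
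\end{lem}

\begin{proof}
Filter $B$ by the leading exponent $\alpha\in\bN^j$ in $z$, for the graded lexicographic order. Then $\zeta=|\alpha|$. If $\alpha_a\ge1$, then $\partial_a$ maps the graded piece of exponent $\alpha$ injectively to that of exponent $\alpha-e_a$. It lowers the degree by one and raises $w$ by at least $\nu$. Hence, for every $\beta$ with $\beta_a\ge1$ and every $\tau$,
\begin{equation}\label{eq:inject}
{\Pr}_s(\alpha=\beta,\ W\ge\tau)\le q\,{\Pr}_s(\alpha=\beta-e_a,\ W\ge\tau+s\nu).
\end{equation}
The same inequality holds with the conditions on $W$ omitted.

Multiply the latter version by $\beta_a\psi(|\beta|)$, where $\psi\ge0$, and sum over $a$ and $\beta$. This gives
\[
\bE_s[\zeta\,\psi(\zeta)]\le q\,\bE_s[(\zeta+j)\,\psi(\zeta+1)].
\]
Taking $\psi=1$, we get $\bE T\le j$. Taking $\psi(\zeta)=(s\zeta-j)_+$, we get
\[
\bE_s\big[((1-q)\zeta-qj)(T-j)_+\big]\le s\,\bE_s[\zeta+j].
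\]
In the limit, $\bE(T-j)_+^2\le\bE T\le j$. So $\bE(T-j)_+\le\sqrt j$.

Now let $\varphi\ge0$ be a nondecreasing function on $\bR$. In the same way, \eqref{eq:inject} gives $\bE_s[\zeta\,\varphi(W+s\nu)]\le q\,\bE_s[(\zeta+j)\varphi(W)]$. Equivalently,
\[
\bE_s\big[\zeta\,(\varphi(W+s\nu)-\varphi(W))\big]\le\bE_s\big[(qj-(1-q)\zeta)\,\varphi(W)\big].
\]
The choice $\varphi(\tau)=\tau_+$ gives the first part of (1). The choice
\[
\varphi(\tau)=\min\{(\tau-\mu+D)_+,\,2D+s\nu\}
\]
gives (2).

Finally, let $j=1$ and $w\ge0$. Iterating \eqref{eq:inject} gives $\Pr_s(\zeta\ge l)\le q^l\Pr_s(W\ge ls\nu)$. Sum over $l\ge1$ and apply Markov's inequality to obtain
\[
\bE T\le\int_0^\infty\exp(-\tau)\min\Big\{1,\frac{\bE W}{\nu\tau}\Big\}\,d\tau<1.\qedhere
\]
\end{proof}

\subsection{Spreading a valuation}

We call a homogeneous rational vector field $\eta$ on $Y$ a \emph{translation} if we can write
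\[
\bC(Y)=\mathbb F(z),\qquad\eta=\partial/\partial z,\qquad B\subseteq\mathbb F[z],\qquad\Omega=\Omega_0\wedge dz,
\]
with $\Omega_0$ a top form of $\mathbb F$. Every nonzero homogeneous derivation of $B$ of negative degree is a translation. We write $\deg_\eta$ for the degree in $z$, and put
\[
\rho(\eta)=\bE[s\deg_\eta].
\]
The first estimate in Lemma \ref{lem:count}, with $q^m$ in place of $q$, shows that
\begin{equation}\label{eq:rho}
\rho(\eta)\le1/m\quad\text{if $\eta$ is a derivation of $B$ of degree $-m<0$.}
\end{equation}

For a translation $\eta$, a valuation $w$ and $\kappa\in\bQ$, define
\[
w^\kappa(g)=\min_{i\ge0}\big(w(\eta^ig)-i\kappa\big)\qquad(g\in B).
\]

\begin{lem}\label{lem:spread}
The function $w^\kappa$ is a valuation, and $w^\kappa(\eta g)\ge w^\kappa(g)+\kappa$. There is a number $\nu\in\bQ$ with the following properties.
\begin{enumerate}
\item We have $w^\kappa=w$ for $\kappa\le\nu$. In particular, $w(\eta g)\ge w(g)+\nu$.
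\item We have $A(w^\kappa)=A(w)-(\kappa-\nu)_+$ for all $\kappa$.
\item Suppose that $\eta$ is a derivation of $B$ of degree $-1$, and that $w\ge-\ell\deg$ for some rational $\ell>0$. Then $w^\ell\ge-\ell\deg$, and for $0<\lambda\le1/(2\ell)$,
\[
\log\bE\exp(-\lambda W^\ell)\le\log\bE\exp(-\lambda W)+\frac{\lambda}{1-\lambda\ell}(\ell-\nu)_+ .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \S\ref{sec:gauss}, after a finite extension of $\mathbb F$ the valuation $w$ is a Gauss extension in which some $z-z_0$ has weight $-\nu$. The definition then shows that $w^\kappa$ is the Gauss extension with weight $-\max\{\nu,\kappa\}$. It is $\bG_m$-invariant because $\eta$ is homogeneous. Together with \eqref{eq:gauss}, this proves everything except (3).

In (3), the bound $w^\ell\ge-\ell\deg$ follows from the definition. For the inequality we may assume $\nu<\ell$. Fix $s$, and for $\nu\le\kappa\le\ell$ let
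\[
\Phi(\kappa)=\sum_g\exp\big(-s(\deg g+\lambda w^\kappa(g))\big),
\]
where $g$ runs over a homogeneous basis compatible with $w^\kappa$. Here we allow real $\kappa$, with the same formula for $w^\kappa$. The series converges because $\lambda\ell\le1/2$. The function $\Phi$ is Lipschitz, because $w^\kappa(g)$ is $(\deg g)$-Lipschitz in $\kappa$.

The derivation $\eta$ induces an operator $\bar\eta$ on the graded ring of $w^\kappa$, of degree $-1$ and weight $\kappa$. Let $i(g)$ be the largest $i$ such that $\bar\eta^{\,i}$ does not kill the initial form of $g$. In any fixed degree we have
\[
w^{\kappa+\epsilon}(g)=w^\kappa(g)-\epsilon\,i(g)
\]
for small $\epsilon>0$. Choose the basis so that its initial forms are also compatible with the kernels of the powers of $\bar\eta$. Let $\Phi_i$ be the part of the sum with $i(g)=i$. Then the right derivative of $\Phi$ is $s\lambda\sum i\Phi_i$.

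For $i\ge1$, the operator $\bar\eta$ maps the $i$-th graded piece of the kernel filtration injectively to the previous one. Therefore $\Phi_i\le q'\Phi_{i-1}$, where $q'=\exp(-s(1-\lambda\kappa))$. It follows that $\sum i\Phi_i\le q'\sum(i+1)\Phi_i$, and so
\[
\frac{\sum i\Phi_i}{\Phi}\le\frac{q'}{1-q'}\le\frac1{s(1-\lambda\ell)}.
\]
Thus the right derivative of $\log\Phi$ is at most $\lambda/(1-\lambda\ell)$. Integrate from $\nu$ to $\ell$, and let $s\to0$.
\end{proof}

\begin{lem}\label{lem:pole}
Let $\eta$ be a translation such that every $\eta(y_i)$ is constant. Suppose that $\eta$ has a pole along a prime divisor $\Gamma\subseteq Y$ on which some nonzero element of $B_1$ vanishes. Then $\rho(\eta)\ge1$, and if equality holds then the pole is simple.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:spread} to $w=\ord_\Gamma$, and put $p=-\nu$. By part (1), $p$ is at least the order of the pole. So $p\ge1$, and $A(w^0)=1-p$. We also have $w^0(y_i)\ge0$ and $w^0\ge w-p\deg_\eta$.

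Evaluate the last inequality on a basis compatible with $w$ and $\deg_\eta$. Among all bases of a graded piece, a compatible one maximizes the sum of the values of $w^0$. By \eqref{eq:regular} we get
\[
\bE W^0\ge\bE W-p\rho(\eta)\ge1-p\rho(\eta).
\]
Lemma \ref{lem:ks} now gives $p(1-u\rho(\eta))\le1-u$, which implies both assertions.
\end{proof}

\section{Proof of Theorem \ref{thm:center}}\label{sec:criterion}

We prove a more flexible statement, which can also be applied after zooming in on a singular point.

\begin{thm}\label{thm:criterion}
Assume \eqref{eq:star}. Let $\cR$ be a K-polystable model with $v(x_0)=0$. Suppose that the reductions of the equations have the form
\[
\bar F_i=x_0^{d_i-m_i}G_i,\qquad\deg G_i=m_i\ge1 .
\]
Let $\Sigma\subseteq\bP^{N-1}$ be the set of common zeros of the $G_i$ at which their Jacobian matrix has rank less than $k$. Assume that the center of $\cR$ is not contained in $\Sigma$, and that one of the following holds:
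\begin{enumerate}
\item[(a)] $\Sigma$ is finite;
\item[(b)] $\Sigma\setminus(x_0=0)$ is finite, and $m_i\le d_i/2$ for all $i$.
\end{enumerate}
Then $\cR=\bO[x]/(F)$.
\end{thm}

Theorem \ref{thm:center} is case (a) with $m_i=d_i$. The rest of this section is the proof of Theorem \ref{thm:criterion}.

\subsection{The limit of the translations}

Take a thickening $\cS$ which does not split, and let $b\ge0$ be its level. Let $V$ be the $\bC$-span of the vector fields $\partial/\partial x_a$. We first claim that
\begin{equation}\label{eq:stable}
t^b\partial(\cS)\subseteq\cS\qquad\text{for all }\partial\in V.
\end{equation}
Since $\cS$ is finitely generated, there is a least $b'\in\bQ$ such that $t^{b'}V$ preserves $\cS$. Some element of $t^{b'}V$ then induces a nonzero derivation of $B$ of degree $-1$. If $b'>b$, this derivation kills every $y_i$, because $t^{b'}\partial y_i=t^{b'-b}\partial F_i$. This contradicts Lemma \ref{lem:thick}(4), and \eqref{eq:stable} follows.

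Suppose that $b=0$. By \eqref{eq:stable}, the $m$-th derivatives of an element of $\cS_m$ lie in $\cS_0=\bO$. Hence $\cS=\bO[x]$, and the theorem holds. We therefore assume $b>0$, and show that $\cS$ splits.

Let $\partial\in V$ act on $B$ as the reduction of $t^b\partial$. These are commuting derivations of degree $-1$, and they kill the $x_a$. In the domain $B$ we have $\bar F_i=0$ and $x_0\ne0$. So $G_i=0$ in $B$, and
\begin{equation}\label{eq:jac}
\partial(y_i)=x_0^{d_i-m_i}\,(\partial G_i)(x).
\end{equation}
Here $\partial G_i$ denotes the usual derivative of the polynomial $G_i$.

Let $Y_\Sigma\subseteq Y$ be the preimage under $x\colon Y\to\bA^N$ of the affine cone over $\Sigma$, including the origin. By the assumption on the center, $Y_\Sigma\ne Y$. Thus the matrix \eqref{eq:jac} has generic rank $k$. The derivations in $V$ therefore span a $\bC(Y)$-vector space of dimension
\[
j=k+c\qquad\text{with }c\ge0 .
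\]

Choose a basis $\partial_1,\dots,\partial_j\in V$ of this space, and define $\zeta$ and $T$ as in \S\ref{sec:orbits}. The elements \eqref{eq:jac} are invariant, so $\zeta(y_i)=1$. Applying Lemma \ref{lem:ks} to $-\zeta$ and using \eqref{eq:Azeta}, we find that
\begin{equation}\label{eq:lower}
u\,\bE T\ge j-\sum_{i=1}^k\Big(1-\frac u{d_i}\Big)>c .
\end{equation}
Since $\bE T\le j$, this implies
\begin{equation}\label{eq:ck}
\frac{1-u}u\,c\le k,\qquad\bE(j-T)_+=(j-\bE T)+\bE(T-j)_+\le k+\sqrt j .
\end{equation}

Define an ideal $\fz\subseteq B$ by $\fz=(x_0,\dots,x_{N-1})$ in case (a), and by $\fz=(x_0)$ in case (b). Put $h=d/2$, so that $h\ge10^4k$. In both cases, \eqref{eq:jac} shows that every valuation $w\ge0$ satisfies
\begin{equation}\label{eq:depth}
w(\partial y_i)\ge h\,w(\fz).
\end{equation}
We distinguish two cases, according to the size of $\lct(Y;\fz)$.

\subsection{Large threshold}

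\begin{lem}\label{lem:koszul}
If $\lct(Y;\fz)>c+2$, then $c=0$, and $Y_\Sigma$ has codimension at least two.
\end{lem}

\begin{proof}
A principal ideal has threshold at most one, so we are in case (a). Put $U=Y\setminus Y_\Sigma$.

We first show that, for any $\bG_m$-equivariant reflexive sheaf $\cL$ of rank one on $Y$,
\begin{equation}\label{eq:vanish}
H^i(U,\cL)=0\qquad(1\le i\le c).
\end{equation}
Since $Y$ is klt, the algebra $\bigoplus_{m\ge0}\cL^{[m]}$ is finitely generated \cite{BCHM10}. Its $\Proj$ is a small equivariant modification $\pi\colon Y^+\to Y$, on which the transform $\cL^+$ is $\bQ$-Cartier and $\pi$-ample. The variety $Y^+$ is klt with trivial canonical class. So $\cL^+$ is Cohen--Macaulay, and $R\pi_*\cL^+=\cL$ by Kawamata--Viehweg vanishing.

As $\pi$ is crepant, the zero locus of $\fz$ on $Y^+$ has codimension at least $c+3$. A component of $\pi^{-1}(Y_\Sigma)$ maps into a line of $\bA^N$. It is closed and $\bG_m$-invariant, so it meets $\pi^{-1}(o)$. Cutting it with one suitable linear form gives a nonempty subset of the zero locus of $\fz$. Hence $\pi^{-1}(Y_\Sigma)$ has codimension at least $c+2$. Taking $\cL=\cO_Y$, we get the assertion about $Y_\Sigma$. For $1\le i\le c$, the Cohen--Macaulay property gives
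\[
H^i(U,\cL)=H^i(\pi^{-1}U,\cL^+)=H^i(Y^+,\cL^+)=H^i(Y,\cL)=0,
\]
which proves \eqref{eq:vanish}.

Suppose now that $c\ge1$. The Jacobian matrix of the $G_i$ gives an exact sequence of vector bundles
\[
0\to\cM\to V\otimes\cO_U\to\cO_U^{\oplus k}\to0 .
\]
By \eqref{eq:jac}, the image of $\cM$ in $T_U$ has rank $c$ and kills every $y_i$. Its determinant spans a saturated rank one subsheaf $\cL$ of the sheaf of $c$-vector fields on $Y$. We obtain a nonzero map $\bigwedge^c\cM\to\cL|_U$.

The bundle $\bigwedge^c\cM^*$ has the Koszul resolution
\[
0\to\operatorname{Sym}^c(\cO_U^{\oplus k})\to\dots\to\cO_U^{\oplus k}\otimes{\textstyle\bigwedge^{c-1}}V^*\to\cO_U\otimes{\textstyle\bigwedge^c}V^*\to{\textstyle\bigwedge^c}\cM^*\to0 .
\]
It is locally split, so it stays exact after tensoring with $\cL$. By \eqref{eq:vanish}, our map extends to a map $\bigwedge^cV\otimes\cO_U\to\cL|_U$. Give $V$ degree $-1$. Then the original map preserves degrees, and we can choose an extension that does too. So $\cL|_U$ has a nonzero section of degree $-c$. It extends to $Y$, contradicting Lemma \ref{lem:thick}(4).
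\end{proof}

\subsection{Small threshold}

This is where \eqref{eq:star} is needed.

\begin{lem}\label{lem:key}
If $\lct(Y;\fz)\le c+2$, then $c=0$ and $\bE T<1$.
\end{lem}

\begin{proof}
Put $M=c+2$ and $m=\lceil\lct(Y;\fz)\rceil\le M$. Let $w$ be a $\bG_m$-invariant divisorial valuation computing the threshold, scaled so that $w(\fz)=1$. Then $A(w)\le m$. By Lemma \ref{lem:ks},
\begin{equation}\label{eq:EW}
u\,\bE W\le M .
\end{equation}
The ideal $\fz$ has height at least $m$, and $B$ is Cohen--Macaulay. So $\fz$ contains a regular sequence of $m$ linear forms, and \eqref{eq:regular} holds.

\medskip\noindent\emph{Step 1: spreading $w$.}
Let $0<\ell\le h$ be rational. Apply the operation $w\mapsto w^\ell$ successively for some of the derivations $\partial_a$, and call the result $w'$. Since the derivations commute, each one that we use raises $w'$ by at least $\ell$. The elements $\partial_ay_i$ are invariant, so \eqref{eq:depth} gives $w'(y_i)\ge0$.

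Put $\delta=A(w)-A(w')\ge0$ and $\mu=m-\delta$. By \eqref{eq:regular} and Lemma \ref{lem:spread},
\begin{equation}\label{eq:mgf}
\log\bE\exp(-\lambda W')\le-m\log(1+\lambda)+\frac{\lambda\delta}{1-\lambda\ell}\qquad\Big(0<\lambda\le\frac1{2\ell}\Big).
\end{equation}
Letting $\lambda\to0$ gives $\bE W'\ge\mu$. On the other hand, $u\,\bE W'\le A(w')\le\mu$ by Lemma \ref{lem:ks}. Since $u<1$, we conclude that
\begin{equation}\label{eq:mu}
0\le\delta\le m,\qquad\mu\le\bE W'\le\mu/u .
\end{equation}

\medskip\noindent\emph{Step 2: the case $M\le h/3$.}
Apply Step 1 with $\ell=h$ and a single derivation $\partial_a$. By Lemma \ref{lem:spread}(1),(2), the bound $\delta\le M$ shows that $\partial_a$ raises $w$ itself by at least $h-M$. This holds for every $a$. So Lemma \ref{lem:count}(1) and \eqref{eq:EW} give
\[
u\,\bE T\le\frac{jM}{h-M}.
\]
If $c\ge1$, comparing with \eqref{eq:lower} yields
\[
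h-M<\frac{(c+k)M}c\le M+3k .
\]
This is impossible, as $M\le h/3$ and $h\ge10^4k$. Hence $c=0$.

If $k=1$, then $\bE T<1$ by Lemma \ref{lem:count}(1). If $k\ge2$, then $ud\ge5k$ by \eqref{eq:star}, and so
\[
\bE T\le\frac{4k}{u(d-4)}<1 .
\]

\medskip\noindent\emph{Step 3: the case $M>h/3$ does not occur.}
Apply Step 1 with $\ell=h/3$ and all of $\partial_1,\dots,\partial_j$. Note that
\[
3333k\le\ell\le M .
\]
We show that $W'$ is concentrated near $\mu$. Take $\lambda=1/(2\sqrt{\ell M})$ in \eqref{eq:mgf}. Using \eqref{eq:mu}, we get
\[
\log\bE\exp\big(\lambda(\mu-W')\big)\le\tfrac12m\lambda^2+2\lambda^2\ell\delta\le3\lambda^2\ell M<1 .
\]
Since $\tau_+\le\lambda^{-1}\exp(\lambda\tau-1)$ for all real $\tau$, it follows that $\bE(\mu-W')_+\le2\sqrt{\ell M}$. By \eqref{eq:mu} and \eqref{eq:ck},
\[
\bE W'-\mu\le\frac{1-u}uM\le\frac{kM}c\le2k .
\]
Therefore
\[
\bE|W'-\mu|\le4\sqrt{\ell M}+2k\le D/2,\qquad\text{where }D=9\sqrt{\ell M}.
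\]

The event $|W'-\mu|>D$ thus has probability at most $1/2$. As $T\le j+(T-j)_+$, it contributes at most $j/2+\sqrt j$ to $\bE T$. We have
\[
\bE T>c\ge0.999M,\qquad j\le1.001M,\qquad\sqrt j\le0.02M,
\]
and hence
\[
\bE\big[T\cdot\mathbf 1_{|W'-\mu|\le D}\big]\ge0.47M .
\]
Now apply Lemma \ref{lem:count}(2) to $w'$, with $\nu=\ell$. By \eqref{eq:ck},
\[
0.47\,\ell M\le18\sqrt{\ell M}\,\big(k+\sqrt j\,\big)\le18kM+18.1\sqrt\ell\,M .
\]
Dividing by $\ell M$ gives
\[
0.47\le\frac{18}{3333}+\frac{18.1}{\sqrt{3333}}<0.33,
\]
a contradiction.
\end{proof}

\subsection{Splitting}

\begin{proof}[End of the proof of Theorem \ref{thm:criterion}]
By Lemmas \ref{lem:koszul} and \ref{lem:key}, we have $j=k$. In the notation of \S\ref{sec:orbits}, the $y_i$ are $k$ affine linear functions of $z_1,\dots,z_k$ over $\mathbb F$ with independent linear parts. So
\[
B\subseteq\mathbb F[y_1,\dots,y_k].
\]
The fields $\eta_i=\partial/\partial y_i$ are commuting translations of degrees $-d_i$, and $\rho(\eta_i)\le\bE T$. It is enough to prove that they are regular, since then $\cS$ splits. As $Y$ is normal, we only have to exclude poles along divisors.

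Outside $Y_\Sigma$, the Jacobian matrix of the $G_i$ locally has a right inverse. By \eqref{eq:jac}, the field $x_0^{d_i-m_i}\eta_i$ is there a combination of elements of $V$ with regular coefficients. Hence a polar divisor $\Gamma$ of $\eta_i$ lies in $(x_0=0)\cup Y_\Sigma$.

If $x_0$ does not vanish on $\Gamma$, then $\Gamma$ maps to a single point $p\in\Sigma$. The center of $\cR$ is not $p$, so some linear form vanishing at $p$ is nonzero in $B$. Thus Lemma \ref{lem:pole} applies to every polar divisor.

If $\lct(Y;\fz)\le2$, then $\rho(\eta_i)<1$ by Lemma \ref{lem:key}, and there are no poles.

If $\lct(Y;\fz)>2$, then $Y_\Sigma$ contains no divisor by Lemma \ref{lem:koszul}. So $x_0^{d_i-m_i}\eta_i$ is a derivation of $B$, of degree $-m_i$. Multiplication by the invariant $x_0$ does not change $\rho$, and \eqref{eq:rho} gives $\rho(\eta_i)\le1$. By Lemma \ref{lem:pole}, the poles of $\eta_i$ are simple. Hence $x_0\eta_i$ is already a derivation of $B$, and $\rho(\eta_i)\le1/(d_i-1)<1$. Again there are no poles.
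\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The singular points of $X$ are isolated, by Definition \ref{defn:ordinary}(1). Suppose first that $X$ is a cone. The exceptional divisor of the blowup of its vertex has log discrepancy $r-1$. Its expected order of vanishing for $-K_X$ is $rn/(n+1)$, which is larger. So $X$ is not K-semistable.

Assume from now on that $X$ is not a cone. Consider the family
\[
F_i=f_i+t\phi_i,
\]
where the $f_i$ generate the ideal of $X$ and the $\phi_i$ are general forms of degrees $d_i$. Its general fibre is K-stable by Theorem \ref{thm:known}(4), which is \cite[Theorem 1.3]{CDG26}. So it has a K-polystable model. We claim that \emph{every} K-polystable model $\cR$ equals $\bO[x]/(F)$. By Theorem \ref{thm:criterion}, we need only rule out that the center is a singular point $p$.

Choose coordinates, weights $\omega_a$ and generators at $p$ as in Definition \ref{defn:ordinary}. Changing the generators transforms the $\phi_i$ by an invertible linear map. As there are finitely many singular points, we may assume that the values $\phi_i(p)$ are general in the new generators. Since the center is $p$, we have $v(x_0)=0$ and
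\[
\epsilon:=\min_{a\ge1}\frac{v(x_a)}{\omega_a}>0 .
\]
Put $\xi_a=t^{-\epsilon\omega_a}x_a$ for $a\ge1$. These elements lie in $\cR$, and at least one of them is nonzero in $\bar R$.

Let $e_i$ be the weighted degree of $g_i$. If $\epsilon e_i>1$, then $t^{-1}F_i$ lies in $\bO[x_0,\xi]$ and reduces to $\phi_i(p)x_0^{d_i}$. This reduction must vanish in $\bar R$, contradicting $v(x_0)=0$. Thus $\epsilon e_i\le1$ for all $i$.

The equations $F_i'=t^{-\epsilon e_i}F_i$ therefore lie in $\bO[x_0,\xi]$. Let $m_i$ be the usual degree of $g_i$. Then
\[
\bar F_i'=x_0^{d_i-m_i}G_i,\qquad G_i(1,\xi)=g_i(\xi)+c_i,
\]
where $c_i=\phi_i(p)$ if $\epsilon e_i=1$, and $c_i=0$ otherwise.

We check the hypotheses of Theorem \ref{thm:criterion} in the coordinates $(x_0,\xi)$. If all the $c_i$ vanish, then Definition \ref{defn:ordinary}(1) shows that $\Sigma\setminus(x_0=0)$ contains at most the point $\xi=0$. Otherwise $c_i\ne0$ exactly when $e_i$ is maximal. In this case Definition \ref{defn:ordinary}(2) and generic smoothness show that $\Sigma\setminus(x_0=0)$ is empty. Since $x_0$ and some $\xi_a$ are nonzero in $\bar R$, the new center is not contained in $\Sigma$.

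If $p$ is of low degree, hypothesis (b) holds. If $p$ is ordinary, then $G_i(0,\xi)=g_i(\xi)$. So $\Sigma$ does not meet $(x_0=0)$, and hypothesis (a) holds.

In either case Theorem \ref{thm:criterion} gives $\bar R=\bC[x_0,\xi]/(\bar F')$. The ideal $(\bar F')$ is prime of height $k$, so the $\bar F_i'$ are minimal generators of it. It does not contain $x_0$, so it contains every $G_i$. Minimality now forces $m_i=d_i$ for all $i$. Then $p$ is ordinary and $f_i=g_i$ for all $i$, which means that $X$ is a cone. This contradiction proves the claim. In particular, $X$ is klt and K-polystable.

A K-polystable Fano variety has reductive automorphism group, and it is K-stable if this group is finite \cite{Xu25}. So it remains to exclude a nontrivial $\bG_m$-action. Such an action is linear. Choose coordinates $x_a$ which are eigenvectors, with weights $\lambda_a$ not all equal and with minimum zero. Choose generators $f_i$ which are also eigenvectors.

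For small rational $\epsilon>0$, write the equations $F_i$ in the coordinates $x_a'=t^{-\epsilon\lambda_a}x_a$. After division by suitable powers of $t$, they reduce to $f_i(x')$. This gives a K-polystable model, with central fibre $X$, which differs from $\bO[x]/(F)$ in degree one. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In (1), we have $n+1\le r+kd$, so \eqref{eq:star} follows from $r\ge6k^2$ and $d\ge20000k$. At a node, we can choose the equations so that $k-1$ of them have independent linear parts and the last one has no linear part. The quadratic part of the last equation is nondegenerate on the common kernel of the linear parts. Thus the node is ordinary in the sense of Definition \ref{defn:ordinary}.

The vertex of a cone would have multiplicity $\prod d_i$. So in both (1) and (2) the variety is not a cone, and Theorem \ref{thm:main} applies.
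\end{proof}

\begin{rem}
Outside Lemma \ref{lem:key}, the argument only uses $d\ge3$. Proving that lemma in a larger range of degrees would extend Theorems \ref{thm:main} and \ref{thm:center} to the same range.
\end{rem}

\end{document}
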